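\documentclass[12pt,a4paper]{amsart}
\usepackage{amsmath,amsfonts,amssymb,amsthm}
\usepackage[shortlabels]{enumitem}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{thmx}{Theorem}
\renewcommand{\thethmx}{\Alph{thmx}}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{proposition}[theorem]{Proposition}

\newcommand{\bbC}{\mathbb{C}}
\newcommand{\bbR}{\mathbb{R}}
\newcommand{\bbZ}{\mathbb{Z}}
\newcommand{\bbD}{\mathbb{D}}
\newcommand{\bbP}{\mathbb{P}}
\newcommand{\cC}{\mathcal C}
\newcommand{\cD}{\mathcal D}
\newcommand{\cF}{\mathcal F}
\newcommand{\cK}{\mathcal K}
\newcommand{\cM}{\mathcal M}
\newcommand{\cP}{\mathcal P}
\newcommand{\cS}{\mathcal S}
\newcommand{\cV}{\mathcal V}
\newcommand{\cZ}{\mathcal Z}
\newcommand{\End}{\operatorname{End}}
\newcommand{\Poly}{\operatorname{Poly}}
\newcommand{\diag}{\operatorname{diag}}
\newcommand{\St}{\operatorname{St}}

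\title[The Kupka--Smale property in a fixed degree]{The Kupka--Smale property for endomorphisms of the projective plane of a fixed degree}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
A map is \textit{Kupka--Smale} if its periodic orbits are hyperbolic and their stable and unstable manifolds are transverse. We prove that for every $d\ge2$, the Kupka--Smale maps form a residual set of full measure among the holomorphic endomorphisms of $\bbP^2$ of degree $d$. This is the non-invertible counterpart of the theorem of Buzzard, Hruska and Ilyashenko on polynomial automorphisms. We obtain the same result for complex and real polynomial maps of the plane of any degree $d\ge3$. The proof follows a hypothetical unbreakable tangency until the contracting eigenvalue of the saddle reaches the unit circle. We then carry the tangency across the circle, where it is incompatible with the resonances.
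\end{abstract}
\maketitle

\section{Introduction}

Let $\End_d$ be the space of holomorphic endomorphisms of $\bbP^2$ of algebraic degree $d\ge2$. Let $\Poly_d$ be the space of polynomial maps of $\bbC^2$ of degree $d$ that extend holomorphically to $\bbP^2$. It is Zariski open in the vector space of all polynomial maps of degree at most $d$. When we work in $\Poly_d$, the phase space is $\bbC^2$.

A cycle of a map $f$ is \textit{hyperbolic} if it has no eigenvalue of modulus one. A \textit{connection} is an orbit $(z_j)_{j\in\bbZ}$ that tends to a hyperbolic cycle as $j\to-\infty$, and to a hyperbolic cycle, possibly the same one, as $j\to+\infty$. It is \textit{transverse} if
$$
Df^{j-i}\big(T_{z_i}W^u_{\rm loc}\big)+T_{z_j}W^s_{\rm loc}=T_{z_j}\bbP^2\qquad\text{for } i\ll0\ll j.
$$
Here $W^u_{\rm loc}$ belongs to the first cycle and $W^s_{\rm loc}$ to the second. The cycles need not be saddles, so the condition also restricts the orbits of critical points. The map $f$ is \textit{Kupka--Smale} if all its cycles are hyperbolic and all its connections are transverse.

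The classical theorem of Kupka and Smale says that this property is generic among smooth diffeomorphisms. It was extended to smooth endomorphisms by Shub~\cite{Shub} and to holomorphic automorphisms of $\bbC^n$ by Buzzard~\cite{Buzzard_KS}. These spaces are infinite dimensional, and one can perturb a map near one point of an orbit while hardly changing it elsewhere. No such perturbation exists when the degree is fixed. Hyperbolicity of cycles can still be obtained by algebraic arguments, as in~\cite{Kaloshin}. A tangency of invariant manifolds, however, is a transcendental condition, and one has to show that it cannot hold identically in the coefficients. For invertible maps of the plane this was achieved by Buzzard, Hruska and Ilyashenko.

\begin{theorem}\cite{BHI}\label{BHI_theorem}
Kupka--Smale maps form a residual set of full Lebesgue measure in the space of polynomial automorphisms of $\bbC^2$ of a fixed dynamical degree $d\ge2$.
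\end{theorem}

Their proof continues a heteroclinic point through the parameter space to the horseshoe locus. It uses the fact that both invariant manifolds of a saddle are parametrized by entire functions. For a non-invertible map the stable manifold has no such parametrization, and a heteroclinic point may run off to its boundary. To our knowledge, the analogue of Theorem~\ref{BHI_theorem} for $\End_d$ has not been known for any $d\ge2$. It cannot be deduced from density of hyperbolicity, since $\End_d$ contains Newhouse domains when $d$ is large~\cite{Buzzard_Newhouse}.

Throughout the paper, $\cF$ stands either for $\End_d$ with $d\ge2$, or for $\Poly_d$ with $d\ge3$. Our main result is:

\begin{thmx}\label{main_theorem_1}
Kupka--Smale maps form a residual subset of full Lebesgue measure in $\cF$.
\end{thmx}

For transversality we prove more. Call a set \textit{thin} if it is contained in a countable union of locally closed complex submanifolds of positive codimension.

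\begin{thmx}\label{main_theorem_2}
The maps $f\in\cF$ that have a non-transverse connection form a thin set.
\end{thmx}

This sharper statement can be restricted to real parameters.

\begin{corollary}
For every $d\ge3$, Kupka--Smale maps form a residual set of full measure among the polynomial maps $\bbR^2\to\bbR^2$ of degree at most $d$. For every $d\ge2$, the same is true for the real elements of $\End_d$ acting on $\bbR\bbP^2$.
\end{corollary}
\begin{proof}
A thin set meets the real parameters in a meagre set of measure zero. A non-hyperbolic real cycle has an eigenvalue $\pm1$ or determinant $1$. For each period, this happens only on a proper algebraic subset of $\cF$, by Section~\ref{marked_section}.
\end{proof}

Let us describe the proof. Suppose that a tangency with the stable manifold of a saddle $q$ holds on an open set of parameters. Let $\sigma,\nu$ be the eigenvalues of $q$, with $|\sigma|<1<|\nu|$. We keep the point of tangency close to $q$, at the cost of losing control of one parameter. This parameter stays bounded in suitable coordinates, because it has to avoid an open set where such tangencies are excluded directly (Section~\ref{free_section}). In this way we push $\sigma$ to the unit circle (Section~\ref{proof_section}). A quasianalyticity argument then carries the tangency into the region $|\sigma|>1$ (Section~\ref{crossing_section}). There the invariant curve has poles at the resonances $\sigma^k=\nu$, and the tangency forces some of these poles to disappear. We show that they do not (Section~\ref{tangency_section}).

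The use of boundary values of functions in the disc, and the continuation to a horseshoe in Section~\ref{free_section}, are adapted from~\cite{BHI}. The idea of passing through the unit circle along Diophantine points belongs to the theory of monogenic functions in small divisor problems; see Marmi and Sauzin~\cite{Marmi_Sauzin} and the references there. In our situation the poles accumulate non-tangentially at these points, so we need a different uniqueness theorem. We also rely on an irreducibility theorem of Gorbovickis and Taflin~\cite{GT}.

\subsection*{Open questions}
The following questions are not answered here.
\begin{enumerate}
\item Does Theorem~\ref{main_theorem_1} hold for endomorphisms of $\bbP^k$ with $k\ge3$?
\item Does it hold for $\Poly_2$? We use the assumption $d\ge3$ only for connections from a saddle to a different cycle, in Proposition~\ref{trapping_prop}.
\end{enumerate}

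\section{On crossing the unit circle}\label{crossing_section}

This section contains the local statement on which the paper rests. We call it the Crossing Lemma.

Let $g$ be a holomorphic germ at $0\in\bbC^2$ with
$$
g(0)=0,\qquad Dg(0)=\diag(\sigma,\nu),\qquad |\nu|>1 .
$$
For $M\ge3$, we say that $g$ is \textit{$M$-bounded} if it is defined and bounded by $M$ on the bidisc of radius $1/M$, and $1+1/M\le|\nu|\le M$.

A formal curve $y=w(x)=\sum_{k\ge2}w_kx^k$ is invariant if and only if
$$
(\sigma^k-\nu)w_k=c_k\qquad\text{for all }k\ge2,
$$
where $c_k$ is a polynomial in $w_2,\dots,w_{k-1}$ and the Taylor coefficients of $g$. A relation $\sigma^k=\nu$ with $k\ge2$ is a \textit{resonance of order $k$}. It is \textit{obstructed} if $c_k\ne0$, that is, if no curve tangent to the eigenline of $\sigma$ is invariant to order $k$. This property does not depend on coordinates. If there is no resonance and $\sigma$ is neither zero nor a root of unity, the curve has a unique formal parametrization
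$$
\psi(s)=(s,0)+O(s^2),\qquad g(\psi(s))=\psi(\sigma s).
$$

Fix once and for all a number $\gamma>0$ and a nonempty compact subset $\cK$ of the unit circle with the following properties. Every $\sigma\in\cK$ satisfies $|\sigma^k-1|\ge\gamma k^{-2}$ for all $k\ge1$, and every open arc that meets $\cK$ does so in a set of positive length. We use the coordinate $\zeta=\eta+i\theta=\log\sigma$ and put
$$
\cS^{\pm}:=\bigcup_{e^{i\alpha}\in\cK}\big\{\,0<\pm\eta<1,\ \ |\theta-\alpha|<4N|\eta|\,\big\}.
$$
Here $N$ is a large absolute integer, chosen in the proof of Proposition~\ref{uniqueness_prop}. Thus $\cS^-$ lies inside the unit circle and $\cS^+$ lies outside.

\begin{lemma}[\textbf{Crossing Lemma}]\label{crossing_lemma}
For every $M\ge3$ there is $\varrho_0>0$ with the following properties.
\begin{enumerate}[(i)]
\item\label{cross_1} If $g$ is $M$-bounded and $\sigma\in\overline{\cS^-}$, then $\psi$ converges for $|s|<3\varrho_0$ and satisfies $\|\psi'-(1,0)\|\le1/100$ there. The series $w$ converges and is bounded by $1$ for $|x|<2\varrho_0$.
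\item\label{cross_2} Let $g_\sigma$ be a holomorphic family of $M$-bounded maps with constant $\nu$, parametrized by the eigenvalue $\sigma$ in a neighborhood of $\sigma_*\in\cK$. Let $(x_\sigma(t),y_\sigma(t))$ be holomorphic near $\{\sigma_*\}\times\overline\bbD$, with
$$
\tfrac34\varrho<|x_\sigma(t)|<\tfrac54\varrho\qquad\text{for some }\varrho<\varrho_0 .
$$
Put $H_\sigma(t):=y_\sigma(t)-w_\sigma(x_\sigma(t))$. Suppose that $H_{\sigma_*}$ has no zeros on $\partial\bbD$, and that $H_\sigma$ has a multiple zero in $\bbD$ for all $\sigma\in\cS^-$ close to $\sigma_*$. Then the family has unobstructed resonances arbitrarily close to $\sigma_*$.
\end{enumerate}
\end{lemma}

The proof requires two propositions. The first is based on the classical small divisor estimates, which we use in the following form.

\begin{theorem}[Siegel, Brjuno; see \cite{Poschel}]\label{Siegel_theorem}
Let $g$ be $M$-bounded with $1/3\le|\sigma|\le3$, and let $c>0$. There is $C=C(M,c)$ such that:
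\begin{enumerate}[(a)]
\item if $|\sigma^k-\sigma|$ and $|\sigma^k-\nu|$ are at least $ck^{-2}$ for $2\le k\le K$, then the coefficient of $\psi$ of degree $k\le K$ is bounded by $C^k$;
\item if $|\sigma^a\nu^b-\sigma|$ and $|\sigma^a\nu^b-\nu|$ are at least $c(a+b)^{-2}$ for all $a,b\ge0$ with $a+b\ge2$, then the linearization of $g$ tangent to the identity has its coefficients of degree $k$ bounded by $C^k$.
\end{enumerate}
\end{theorem}

These are the bounds given by the majorant method of~\cite{Poschel}, in which the estimate for a coefficient of degree $k$ involves only the divisors of order at most $k$.

Consider a family $g_\sigma$ as in the Crossing Lemma. Write $\sigma_*=e^{i\alpha_*}$ and $\ell=\log|\nu|$. The resonances of order $k$ lie on the line $\eta=\ell/k$, with spacing $2\pi/k$. The open disc of radius $k^{-3}$ in the $\zeta$-plane about such a resonance is a \textit{hole of order $k$}. Near $\sigma_*$, the holes have large orders and disjoint closures.

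\begin{proposition}\label{bounds_prop}
There is $r=r(M)\in(0,1)$ such that the following holds near $\sigma_*$.
\begin{enumerate}[(i)]
\item\label{bounds_1} If $\sigma\in\overline{\cS^-\cup\cS^+}$ is not in a hole, then $|w_i(\sigma)|\le r^{-i}$ for all $i$.
\item\label{bounds_2} If $e^{i\alpha}\in\cK$ and $|\zeta-i\alpha|\le rK^{-3}$, then $|w_i(\sigma)|\le r^{-i}$ for $i\le K$.
\item\label{bounds_3} Consider a hole of order $k$, with center $\zeta_0$, that meets $\cS^+$. For $\sigma$ in the punctured hole, the invariant curve is parametrized by
$$
s\mapsto\Psi_\sigma\big(s,b(\sigma)s^k\big).
$$
Here $\Psi_\sigma$ fixes $0$, is holomorphic in $\sigma$ on the whole hole, and satisfies $\|D\Psi_\sigma-\mathrm{Id}\|\le1/100$ on the bidisc of radius $r$. The function $b$ satisfies $|b|\le r^{-k}/|\zeta-\zeta_0|$, and it has a pole at $\zeta_0$ if the resonance is obstructed.
\end{enumerate}
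\end{proposition}
\begin{proof}
Below, $c$ and $C$ are positive constants depending only on $M$. Suppose that $e^{i\alpha}\in\cK$, $|\eta|\le1$ and $|\theta-\alpha|\le8N|\eta|$. Then $|\sigma^a-1|\ge ca^{-2}$ for all $a\ge1$. Indeed, if $a^3|\eta|$ is small, then $|\sigma^a-e^{ia\alpha}|\le\gamma a^{-2}/2$, and otherwise $\big||\sigma|^a-1\big|\ge ca^{-2}$. Outside the holes we also have $|\sigma^a-\nu|\ge ca^{-2}$. Hence~\ref{bounds_1} follows from Theorem~\ref{Siegel_theorem}(a). So does~\ref{bounds_2}, since in that disc the divisors of order at most $K$ are comparable to their values at the center.

Now fix a hole as in~\ref{bounds_3}. On its closure, the only divisor that vanishes somewhere is $\sigma^k-\nu$. The Poincar\'e--Dulac procedure gives a formal map $\Psi_\sigma$, tangent to the identity and without the term $x^k$ in its second component, such that
$$
g_\sigma\circ\Psi_\sigma(x,y)=\Psi_\sigma\big(\sigma x,\ \nu y+e(\sigma)x^k\big).
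$$
The function $e$ and the coefficients of $\Psi_\sigma$ are holomorphic on the closed hole. The resonance is obstructed exactly when $e\ne0$ at the center. Put $b=e/(\sigma^k-\nu)$. Away from the center,
$$
\Psi^0_\sigma(x,y):=\Psi_\sigma(x,y+bx^k)
$$
is the linearization of $g_\sigma$, and $b$ is one of its coefficients of degree $k$.

On the boundary of the hole, Theorem~\ref{Siegel_theorem}(b) applies. Indeed, $1<|\sigma|<|\nu|^{1/2}$ there, so each divisor is either bounded below or comparable to one of those estimated above. Hence, on this boundary, $|b|\le C^k$, and $\Psi_\sigma(x,y)=\Psi^0_\sigma(x,y-bx^k)$ is uniformly bounded on a bidisc of fixed size. It remains to apply the maximum principle to $(\zeta-\zeta_0)b$ and to the coefficients of $\Psi_\sigma$, and to decrease $r$.
\end{proof}

Given $A\ge1$, define the \textit{core} of a hole of order $k$ to be the closed concentric disc of radius $e^{-Ak}$. Let $\cV$ be the part of $\cS^+$ that lies in a small neighborhood of $\sigma_*$ and outside the cores.

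\begin{proposition}\label{uniqueness_prop}
There is $A_0=A_0(M)$ such that the following holds for $A\ge A_0$. Let $D$ be holomorphic on $\cV$ with $|D|\le1$. Suppose that
\begin{equation}\label{smallness_eq}
|D|\le\exp(-\eta^{-1/4})
\end{equation}
at all points of $\cV$ where $\eta$ is sufficiently small and $|\theta-\alpha|\le\eta$ for some $e^{i\alpha}\in\cK$. Then $D$ vanishes on $\cV\cap\{|\theta-\alpha_*|<2\eta\}$ near $\sigma_*$.
\end{proposition}
\begin{proof}
Put $\eta_j=\ell/(N^j+\frac12)$. For large $j$, the line $\eta=\eta_j$ misses the holes. For $e^{i\alpha}\in\cK$, consider the segments and rectangles
\begin{align*}
I_j(\alpha)&=\{\eta=\eta_j,\ |\theta-\alpha|\le\eta_j\},\\
R_j(\alpha)&=\{\eta_{j+1}<\eta<2\eta_j,\ |\theta-\alpha|<2\eta_j\}\subset\cS^+ .
\end{align*}
Brownian motion started at any $\zeta\in I_j(\alpha)$ leaves $R_j(\alpha)$ through $I_{j+1}(\alpha)$ with probability at least $c_0/N$, where $c_0>0$ is absolute. We fix $N$ so that $c_0/(2N)\ge N^{-9/8}$.

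Let us estimate the probability of hitting a core first. The cores that meet $R_j(\alpha)$ have orders $k\in[N^j/3,\,3N^{j+1}]$, and there are at most $C(M)$ of each order. The center of such a core is at distance at least $\eta_j|k-N^j-\frac12|/k$ from $\zeta$. The rectangle lies in the disc of radius $10\eta_j$ about this center. By the formula for harmonic measure in an annulus, for large $j$ the core is hit before leaving $R_j(\alpha)$ with probability at most
$$
\frac{2}{Ak}\,\log\frac{10k}{|k-N^j-\frac12|}.
$$
The sum of these numbers over all the cores is at most $C(M)/A$. Thus, if $A_0$ is large, the motion reaches $I_{j+1}(\alpha)$ inside $R_j(\alpha)\cap\cV$ with probability at least $N^{-9/8}$.

Fix a large $j$ and a point $\zeta$ with $\eta=\eta_j$ and $|\theta-\alpha_*|\le\eta_j/2$. For $n>j$, choose at least $cN^n$ points $e^{i\alpha}\in\cK$ with $|\alpha-\alpha_*|\le\eta_j/2$, whose arguments are $3\eta_n$-separated. Here $c>0$ does not depend on $n$. The segments $I_n(\alpha)$ are disjoint. By the strong Markov property, each of them has harmonic measure at least $N^{-9n/8}$ in $\cV\cap\{\eta>\eta_n\}$, as seen from $\zeta$. Since $\log|D|$ is subharmonic and nonpositive, \eqref{smallness_eq} gives
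$$
\log|D(\zeta)|\le-c'\,N^{n}\,N^{-9n/8}\,N^{n/4}=-c'N^{n/8}.
$$
Letting $n\to\infty$, we see that $D$ vanishes on a segment. The component of $\cV$ containing this segment contains the set in the statement, because a path in the sector $|\theta-\alpha_*|<2\eta$ can be rerouted around every core that it meets.
\end{proof}

\begin{proof}[Proof of Lemma~\ref{crossing_lemma}]
Part~\ref{cross_1} follows from Theorem~\ref{Siegel_theorem}(a), as in Proposition~\ref{bounds_prop}. We choose $\varrho_0$ so small that also $\varrho_0\le r/200$ and $\log(r/8\varrho_0)\ge A_0$. To prove~\ref{cross_2}, we define the cores with
$$
e^{-A}=8\varrho/r .
$$

\textit{Step 1: the discriminant.} Let $\sigma$ lie in a hole of large order $k$ that meets $\cS^+$, and let $|\beta|<(4\varrho)^{-k}$. The curve $s\mapsto\Psi_\sigma(s,\beta s^k)$, $|s|<3\varrho$, contains the graph of a function $w_{\sigma,\beta}$ over the disc $|x|<2\varrho$. This function is bounded by $1$ and has the same Taylor coefficients as $w_\sigma$ below degree $k$. The derivative of the parametrization in $\beta$ is $s^k\partial_y\Psi_\sigma$, so
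\begin{equation}\label{beta_derivative_eq}
|\partial_\beta w_{\sigma,\beta}(x)|\ge\tfrac12(\varrho/2)^k\qquad\text{for }\tfrac34\varrho<|x|<\tfrac54\varrho .
\end{equation}
Outside the core we have $|b(\sigma)|\le(8\varrho)^{-k}$, and $w_\sigma=w_{\sigma,b(\sigma)}$.

We consider three kinds of functions: $w_\sigma$ for $\sigma\in\cS^-\cup\cV$, the functions $w_{\sigma,\beta}$, and the Taylor polynomials $w_\sigma^K$ of degree $K$ for $\sigma$ as in Proposition~\ref{bounds_prop}\ref{bounds_2}. All of them are bounded by $1$ on $|x|<2\varrho$. As $\sigma\to\sigma_*$ and $K\to\infty$, they converge to $w_{\sigma_*}$ coefficientwise, hence uniformly on $|x|\le\frac54\varrho$. Let $H_{\sigma,\beta}$ and $H^K_\sigma$ be defined like $H_\sigma$, using $w_{\sigma,\beta}$ and $w^K_\sigma$.

For $H$ close to $H_{\sigma_*}$ in the disc algebra, put
\begin{equation}\label{discriminant_eq}
\cD(H):=\prod_{t\in\bbD,\ H(t)=0}H'(t),
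\end{equation}
where zeros are counted with multiplicity. By the residue formula, $\cD$ is holomorphic. It is therefore bounded and Lipschitz near $H_{\sigma_*}$, and it vanishes exactly when $H$ has a multiple zero. We multiply it by a constant so that $|\cD|\le1$. The function $D(\sigma):=\cD(H_\sigma)$ is holomorphic on $\cV$ and vanishes on $\cS^-$ near $\sigma_*$.

\textit{Step 2: the tangency crosses the circle.} Let $e^{i\alpha}\in\cK$ be close to $\sigma_*$ and let $K$ be large. The function $\cD(H_\sigma^K)$ is holomorphic and bounded by $1$ in the disc $|\zeta-i\alpha|<rK^{-3}$. At points of $\cS^-\cup\cV$ it differs from $D$ by $O((5/8)^K)$. In particular, it is $O((5/8)^K)$ on a radius of the disc. By the two-constants theorem, it is $O(e^{-cK})$ on the concentric disc of half the radius. Taking $K$ comparable to $\eta^{-1/3}$, we obtain~\eqref{smallness_eq}. By Proposition~\ref{uniqueness_prop}, $D$ vanishes on $\cV\cap\{|\theta-\alpha_*|<2\eta\}$ near $\sigma_*$.

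\textit{Step 3: the poles disappear.} Since $\alpha_*/2\pi$ is irrational, the sector $|\theta-\alpha_*|<\eta$ contains resonances of arbitrarily large order $k$. Take one of them. Move towards it along a straight segment, starting at distance $2e^{-Ak}$. At the starting point, $|b|\le(8\varrho)^{-k}$.

As long as $|b|<(4\varrho)^{-k}$ on the segment, the function $\cD(H_{\sigma,b(\sigma)})$ vanishes identically near it, by Step~2 and analytic continuation. On a dense open subset of this neighborhood, a multiple zero $t(\sigma)$ can be chosen locally holomorphically. Differentiating the identity $H_{\sigma,b(\sigma)}(t(\sigma))=0$ and using $\partial_tH=0$, we get
$$
\partial_\zeta H+\frac{db}{d\zeta}\,\partial_\beta H=0 .
$$
Cauchy's estimate on the hole gives $|\partial_\zeta H|\le Ck^3$, with $C$ independent of $k$. Together with~\eqref{beta_derivative_eq}, this gives $|db/d\zeta|\le Ck^3(2/\varrho)^k$. Hence the total variation of $b$ along this part of the segment is at most
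$$
Ck^3(2/\varrho)^k(8\varrho/r)^k=Ck^3(16/r)^k=o\big((4\varrho)^{-k}\big).
$$
So for large $k$, the function $|b|$ never reaches $(4\varrho)^{-k}$. Thus $b$ has no pole, and the resonance is unobstructed.
\end{proof}

\section{The sets of permanent tangencies}\label{tangency_section}

We now introduce the parameter spaces and show that their resonances are generically obstructed. Then we define the analytic sets whose emptiness is to be proved.

\subsection{Maps with marked cycles}\label{marked_section}

Let $\overline\cF$ be the projective space of all triples of forms of degree $d$ if $\cF=\End_d$, and the space of all polynomial maps of degree at most $d$ if $\cF=\Poly_d$. In the first case we consider only cycles on which the triple does not vanish.

Let $\cM_m$ be the space of triples $(f,q,\sigma)$, where $f\in\overline\cF$, the point $q$ has exact period $m$, and $Df^m(q)$ has distinct eigenvalues $\sigma,\nu$, both different from $1$. Let $\cM_{m,n}$ be the space in which we also mark a point $p$ of exact period $n$ on a different cycle. Its eigenvalues $u,u'$ are subject to the same conditions, and $u$ is marked. These spaces are \'etale over $\overline\cF$. Hence they are smooth, and their parts over $\cF$ are dense.

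\begin{theorem}\cite[Theorems 1.6 and 1.7]{GT}\label{GT_theorem}
Over $\End_d$ or $\Poly_d$, $d\ge2$, the space of maps with finitely many marked points of given exact periods, lying on distinct cycles without eigenvalue $1$, is irreducible. It remains irreducible if a simple eigendirection is marked at each of these points.
\end{theorem}

In particular, $\cM_m$ and $\cM_{m,n}$ are irreducible. We write
$$
\chi=(\sigma,\nu)\ \text{ on }\cM_m,\qquad \chi=(\sigma,\nu,u)\ \text{ on }\cM_{m,n}.
$$
The families in Propositions~\ref{obstruction_prop} and~\ref{trapping_prop} below show that $\chi$ is dominant. No cycle of $(x^d,y^d)$ has eigenvalue $1$. It follows that, outside a proper algebraic subset of $\cF$, every point of period $m$ has distinct eigenvalues different from $1$, and so is represented in $\cM_m$.

The next observation allows us to move to a convenient family without changing the eigenvalues.

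\begin{proposition}\label{fibers_prop}
Let $\cM$ be a smooth irreducible quasi-projective variety and let $\chi\colon\cM\to\bbC^e$ be a morphism. Let $\Gamma\subset\cM$ be an irreducible locally closed subvariety of dimension $e$ on which $\chi$ is dominant. Then there is a proper algebraic subset $\Sigma\subset\bbC^e$ such that, over $\bbC^e\setminus\Sigma$, the map $\chi$ is a submersion, $\chi|_\Gamma$ is a finite covering, and every connected component of every fiber of $\chi$ meets $\Gamma$.
\end{proposition}
\begin{proof}
Over the complement of a suitable $\Sigma$, the first two properties hold and $\chi$ is a locally trivial topological fibration~\cite[Corollaire 5.1]{Verdier}. The components of the fibers form a covering of $\bbC^e\setminus\Sigma$. This covering is connected, since $\cM$ is irreducible. The natural map from $\Gamma$ to it is a map of coverings, hence is onto.
\end{proof}

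\begin{proposition}\label{obstruction_prop}
There is a nonempty Zariski open subset of $\cM_m$ in which, for every $k\ge2$, the unobstructed resonances form a nowhere dense analytic subset of the hypersurface $\{\sigma^k=\nu,\ |\nu|>1\}$.
\end{proposition}
\begin{proof}
Let $P(x)=x^2+c$. Consider the curve of pairs $(c,x_0)$ such that $x_0$ has period $m$ under $P$. Let $E$ be an irreducible component of it through a point $(c_0,0)$. The maps
$$
f(x,y)=(P(x),\ \beta y+x),\qquad (c,x_0,\beta)\in E\times\bbC,
$$
with the periodic point over $x_0$, define a surface $\Gamma\subset\cM_m$. On it, $\sigma$ is the multiplier of $x_0$ and $\nu=\beta^m$. So $\chi$ is dominant on $\Gamma$. We remove from $\cM_m$ the set $\chi^{-1}(\Sigma)$ given by Proposition~\ref{fibers_prop}.

Being unobstructed is an algebraic condition on $\{\sigma^k=\nu\}$, away from the finitely many values of $\sigma$ at which there is also a relation of lower order. Suppose it holds on an open piece of this hypersurface. Then it holds on an irreducible component, which contains a whole component of the fiber $\chi^{-1}(\sigma,\sigma^k)$ for infinitely many $\sigma$. Hence it holds at infinitely many points of the curve $\{\sigma^k=\beta^m\}\subset E\times\bbC$, and so generically on a component of this curve. This component is finite over $E$, so it passes through $(c_0,0,0)$. We show that the resonance is obstructed near that point.

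Let $h(s)=x_0+s+\sum_{i\ge2}h_is^i$ satisfy $P^m(h(s))=h(\sigma s)$. A curve $(h(s),y(s))$ is invariant under $f^m$ if and only if
$$
y(\sigma s)-\beta^my(s)=\sum_{j=0}^{m-1}\beta^{m-1-j}P^j(h(s)).
$$
We must show that the coefficient of $s^k$ on the right is nonzero. Write $P^m(x_0+z)=x_0+\sigma z+\varkappa z^2+\dots$, where $\varkappa\ne0$ at $(c_0,0)$. The recursion for $h$ gives
$$
h_i\sim a_i(\varkappa/\sigma)^{i-1}\qquad\text{as }\sigma\to0,
$$
where $\sum a_is^i$ is the inverse of $z+z^2$. All $a_i$ are nonzero. So the term with $j=0$ contributes a quantity of exact order $\beta^{m-1}\sigma^{1-k}$.

For $j\ge1$, the function $P^j(h(s))$ is obtained from $h(\sigma s)$ by applying an inverse branch of $P^{m-j}$. This branch is holomorphic and bounded on a fixed disc about $x_0$. Hence the coefficient of $s^k$ in $P^j(h(s))$ is $\sigma^kO(\sigma^{1-k})=\beta^mO(\sigma^{1-k})$. The contribution of this term is smaller than the first one by a factor $O(\beta^{m-j})$. The sum is therefore nonzero when $\sigma\ne0$ is small.
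\end{proof}

\subsection{Three types of tangencies}\label{types_section}

We compare the stable curve of $q$ with a family of curves $\Phi_\lambda\colon\cC_\lambda\to\bbP^2$, where $\lambda$ is a point of a marked space $\cM$. There are three cases.

\begin{itemize}
\item \textit{Heteroclinic case.} Here $\cM=\cM_{m,n}$ and $\cC_\lambda=\bbC^*$. The map $\Phi_\lambda$ is the restriction of the entire curve determined by
$$
\Phi_\lambda(0)=p,\qquad f^n(\Phi_\lambda(t))=\Phi_\lambda(ut),
$$
and by the choice of an eigenvector $\Phi_\lambda'(0)$. For $f\in\cF$, it exists and is holomorphic in $\lambda$ provided that
\begin{equation}\label{Poincare_eq}
|u|>1\quad\text{and}\quad u^k\ne u'\ \text{ for all }k\ge2 .
\end{equation}
\item \textit{Homoclinic case.} Here $\cM=\cM_m$. The curve is defined in the same way, with $p=f^i(q)$ for a fixed $i$, and with $n=m$, $u=\nu$, $u'=\sigma$.
\item \textit{Critical case.} Here $\cM=\cM_m$, and $\Phi_\lambda$ is the normalization of the critical curve of $f$ in $\bbP^2$.
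\end{itemize}

We fix a nonempty Zariski open set $\Lambda\subset\cM$ on which the following holds:
\begin{itemize}
\item $f\in\cF$, the eigenvalues at the marked points are nonzero, and $\chi$ is a submersion;
\item the cycle of $q$ contains no critical value;
\item there are affine coordinates $(x,y)$ centered at $q$, depending regularly on $\lambda$, in which $Df^m(q)=\diag(\sigma,\nu)$;
\item the vector $\Phi'_\lambda(0)$ is chosen regularly or, in the critical case, the curves $\cC_\lambda$ form a smooth proper family;
\item the triple $(f,q,\sigma)$ lies in the set given by Proposition~\ref{obstruction_prop};
\item $\chi$ avoids the set $\Sigma$ of Proposition~\ref{fibers_prop} for the family $\Gamma$ that is used for the given case in Section~\ref{free_section}.
\end{itemize}
The second condition can be met because it holds near $(x^d,y^d)$ for cycles in $(\bbC^*)^2$.

Let $\Lambda^+\subset\Lambda$ be the open set where~\eqref{Poincare_eq} holds. In the critical case put $\Lambda^+=\Lambda$. Let $\cC$ be the total space of the curves $\cC_\lambda$ over $\Lambda^+$, and let
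$$
\Omega:=\{\lambda\in\Lambda^+\mid |\sigma|<1<|\nu|\}.
$$
We write $\psi_\lambda$ and $w_\lambda$ for the series of Section~\ref{crossing_section} associated with $f^m$ at $q$. For $\lambda\in\Omega$ they describe the local stable manifold. Let $r(\lambda)$ be the supremum of the radii at most $1$ such that, for all $\lambda'$ near $\lambda$, the map $\psi_{\lambda'}$ embeds the disc of that radius and is jointly holomorphic. The function $r(\lambda)$ is positive and lower semicontinuous.

For $j\ge1$, let $\cZ_j$ be the set of triples $(\lambda,t,s)$ with $\lambda\in\Omega$, $t\in\cC_\lambda$ and $|\sigma^js|<r(\lambda)$, such that
\begin{equation}\label{connection_eq}
f^{jm}(\Phi_\lambda(t))=\psi_\lambda(\sigma^js)
\end{equation}
and the derivative of the left side in $t$ is a multiple of $\psi_\lambda'(\sigma^js)$. In the critical case we require more: the whole image of $Df^{jm}(\Phi_\lambda(t))$ must lie in $\bbC\psi_\lambda'(\sigma^js)$. The set $\cZ_j$ is a closed analytic subset of $\{|\sigma^js|<r(\lambda)\}$.

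Let $\cP_j$ be the union of those irreducible components of $\cZ_j$ whose projections to $\Omega$ have nonempty interior. Its points are \textit{permanent tangencies}. We have $\cZ_j\subset\cZ_{j+1}$ and $\cP_j\subset\cP_{j+1}$. Every nonempty open subset of $\cP_j$ contains a local holomorphic section over an open subset of $\Omega$. The following lemma is proved in Section~\ref{proof_section}.

\begin{lemma}\label{main_lemma}
In all three cases, $\cP_j=\varnothing$ for every $j$.
\end{lemma}

\subsection{Tangency curves}

For $\xi\in\partial\bbD$, let $\St(\xi)$ be the interior of the convex hull of $\xi$ and $\frac12\bbD$. Limits at $\xi$ are always taken within $\St(\xi)$. Besides Fatou's theorem, we use two classical results; see~\cite[Chapter VI]{GM}.
\begin{itemize}
\item \textit{Plessner's theorem.} At almost every $\xi$, a holomorphic function on $\bbD$ either has a finite limit or has the whole sphere as its cluster set.
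\item \textit{The Luzin--Privalov theorem.} Let $F$ be holomorphic on an open subset of $\bbD$. Consider the points $\xi$ such that $F$ is defined and not identically zero on the part of $\St(\xi)$ near $\xi$, and tends to $0$ at $\xi$. These points form a set of measure zero.
\end{itemize}

Let $Q$ be a complex manifold with a holomorphic map $(\lambda,s)\colon Q\to\Omega\times\bbC$. Put
$$
Q_j:=\{(z,t)\mid z\in Q,\ (\lambda(z),t,s(z))\in\cP_j\}.
$$
The map $f^{jm}\circ\Phi_\lambda$ is nonconstant on each component of $\cC_\lambda$, so the projection $Q_j\to Q$ has discrete fibers.

Suppose that $\dim Q_j\le1$ for all $j$. Let $X_j$ be the normalization of the one-dimensional part of $Q_j$. The $X_j$ form an increasing sequence of Riemann surfaces, each open in the next. A connected component $X$ of their union is a \textit{tangency curve over $Q$}. By the identity theorem, we have the following property:
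\begin{itemize}
\item[($*$)] a connected subset of $X$ on which $|\sigma^js|<r(\lambda)$, and which meets $X_j$, is contained in $X_j$.
\end{itemize}

If $X$ is hyperbolic, we fix a universal covering $\kappa\colon\bbD\to X$ and view $z,\lambda,t,s$ as maps on $\bbD$. We call $\xi\in\partial\bbD$ \textit{tame} if two conditions hold. First, $(\lambda,s)$ has a limit $(\lambda_*,s_*)\in\Lambda^+\times\bbC$ at $\xi$, and $\sigma_*=\sigma(\lambda_*)$ is not a root of unity. Second, there are $j$ and $r'>|\sigma_*^js_*|$ such that, as we approach $\xi$, eventually $r(\lambda)\ge r'$, and $\psi_\lambda$ converges locally uniformly on $|s|<r'$ to an embedding.

\begin{proposition}\label{tame_prop}
Let $X$ be a hyperbolic tangency curve over $Q$.
\begin{enumerate}[(i)]
\item\label{tame_1} At almost every tame point $\xi$, we have $\kappa(\St(\xi))\subset X_j$ for some $j$, and $t$ has a limit in $\cC$.
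\item\label{tame_2} The points at which $z$ has a limit in $Q$ form a set of measure zero.
\end{enumerate}
\end{proposition}
\begin{proof}
At a tame point we can increase $j$ so that $|\sigma^js|<r(\lambda)$ on all of $\St(\xi)$ and $\kappa(0)\in X_j$. By~($*$), equation~\eqref{connection_eq} holds on $\St(\xi)$ with this $j$. Its right side has a limit $q_*$.

In the critical case, the cluster set of $t$ is a connected subset of the finite set $(f_*^{jm}\circ\Phi_{\lambda_*})^{-1}(q_*)$, where $f_*$ is the limit map. So it is a point.

In the other two cases, we claim that $0$ is not a cluster value of $t$. Otherwise $q_*=f_*^{jm}(p)$ is periodic. By the Luzin--Privalov theorem, we may assume that either $s_*\ne0$ or $s\equiv0$. If $s_*\ne0$, then $q_*$ is not periodic, because the limit of $\psi_\lambda$ is injective and $\sigma_*$ is not a root of unity. If $s\equiv0$, then $q_*=q$, and so $p=q$. Then $f^{jm}\circ\Phi_\lambda$ is injective near $t=0$, uniformly for $\lambda$ near $\lambda_*$, and~\eqref{connection_eq} has no small solution $t\ne0$. This proves the claim. Plessner's theorem now gives~\ref{tame_1}.

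If $z$ has a limit in $Q$ at $\xi$, then $\xi$ is tame. At almost every such point, $(z,t)$ converges in some $Q_j$. Since normalization is a finite map, $\kappa$ then converges in $X$ along the radius to $\xi$. This is impossible for a covering map, which proves~\ref{tame_2}.
\end{proof}

An open set $G\subset\cM$ is \textit{free} if no point of $\bigcup_j\cP_j$ lies over it.

\begin{corollary}\label{vertical_cor}
Let $C$ be a smooth irreducible projective curve. Let $\lambda\colon C\dashrightarrow\cM$ be a rational map along which $\chi$ is constant, and whose image meets a free set. Take $Q=\lambda^{-1}(\Omega)$, with $s$ constant. Then all the sets $Q_j$ are discrete.
\end{corollary}
\begin{proof}
Otherwise there is a tangency curve $X$ over $Q$. The map $z\colon X\to C$ is nonconstant and omits an open set. Removing a point of this open set from $C$, we see that $z$ is a bounded map to an affine curve. Hence $X$ is hyperbolic and $z$ has limits almost everywhere. The set $C\setminus Q$ is countable, so almost all these limits lie in $Q$. This contradicts Proposition~\ref{tame_prop}\ref{tame_2}.
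\end{proof}

\section{Free sets of parameters}\label{free_section}

The goal of this section is to join every relevant level set of $\chi$ to the unit circle by a path inside a free set.

\begin{lemma}\label{free_lemma}
For every $\lambda_0\in\Omega$ there exist a free set $G$, a smooth irreducible locally closed algebraic curve $T\subset\cM$, and a path in $T\cap G$, such that:
\begin{enumerate}[(i)]
\item $\sigma$ is a local coordinate on $T$, and the other components of $\chi$ are constant on $T$;
\item the path starts in the connected component of $\chi^{-1}(\chi(\lambda_0))$ that contains $\lambda_0$;
\item the path ends at a point with $\sigma\in\cK$, and $0<|\sigma|<1$ at all its other points.
\end{enumerate}
\end{lemma}

\subsection{The heteroclinic case}
Here the two cycles can be separated by a trapping region.

\begin{proposition}\label{trapping_prop}
There is an irreducible three-dimensional family $\Gamma\subset\cM_{m,n}$, lying over $\cF$, on which $\chi$ is dominant. It has a neighborhood $G$ in which no orbit tends to the cycle of $p$ in the past and to the cycle of $q$ in the future. In particular, $G$ is free.
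\end{proposition}
\begin{proof}
For $\End_d$, take
$$
f(x,y)=(x^d+c+c'y^d,\ \beta y+y^d).
$$
Mark $q$ on the line $y=0$, where $f$ acts as $x^d+c$. Mark $p$ on the line at infinity, where $f$ acts as $z^d+c'$.

For $\Poly_d$ with $d\ge3$, take $\beta\ne d-1$ and
$$
f(x,y)=\big(x^d+c+(c'-c)y,\ \ 1-(1-y)^{d-1}(1+(d-1-\beta)y)\big).
$$
Mark $q$ on the line $y=0$ and $p$ on the superattracting line $y=1$.

In both cases, let $\sigma$ and $u$ be the eigenvalues along these lines. They are nonconstant algebraic functions of $c$ and of $c'$ respectively, and $\nu=\beta^m$. So $\chi$ is dominant on an irreducible component $\Gamma$ of the marked family.

Let $U\subset\bbP^2$ be a small trapping neighborhood of the line at infinity. In the second case, add to it a thin strip $|y-1|<\varepsilon$. Then $f(\overline U)\subset U$, the cycle of $p$ lies in $U$, and the cycle of $q$ is disjoint from $\overline U$. These conditions are open, and they exclude the orbits in question.
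\end{proof}

\subsection{The homoclinic and critical cases}
Here we use the maps
$$
f_{a,b,\delta}(x,y)=(x^d+a-by,\ x+\delta y^d),\qquad b\ne0 .
$$
For $\delta=0$ they are H\'enon maps, and for $\delta\ne0$ they belong to $\cF$.

\begin{proposition}\label{Henon_prop}
Let $(a,b)$ range over a compact subset of $\bbC\times\bbC^*$, and let the marked cycle range over a bounded subset of $\bbC^2$. For all small $\delta\ne0$ there is a closed bidisc $B$, containing the cycle in its interior, such that the following holds for all $f\in\cF$ close to $f_{a,b,\delta}$.
\begin{enumerate}[(i)]
\item\label{Henon_1} The map $f$ is injective on $B$. Every orbit homoclinic to the cycle lies in $B$. So does every forward orbit of a critical value that converges to the cycle.
\item\label{Henon_2} Suppose that $|b|=1$ and $|a|\ge a_0(d)$. Then, for a suitable sequence of values $\delta\to0$, the sets $\cZ_j$ of the homoclinic and critical cases have no points over these marked maps.
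\end{enumerate}
\end{proposition}
\begin{proof}
We first consider $f=f_{a,b,\delta}$. Write $(x',y')=f(x,y)$ and $|\delta|=\varepsilon^{d^2-1}$. Let $R\ge(4|a|)^{1/d}$ be large enough in terms of $b$ and $d$. If $|x|\ge R$ and $|x|^d\ge2|by|$, then $|x'|\ge|x|^d/4\ge2|x|$. For small $\delta$ we also have $|x'|^d\ge2|by'|$. So such points escape, and every point with bounded orbit satisfies
\begin{equation}\label{bounded_eq}
|x|\le\max\big(R,\ |2by|^{1/d}\big).
\end{equation}

Let $(x,y)$ be a critical point with bounded orbit. Then $d^2\delta(xy)^{d-1}=-b$, so $|xy|\asymp\varepsilon^{-d-1}$. By~\eqref{bounded_eq}, $|y|\gtrsim\varepsilon^{-d}$. Applying~\eqref{bounded_eq} to $(x',y')$ gives $x'=o(|y|)$ as $\delta\to0$. Hence $x^d\sim by$, and
\begin{equation}\label{critical_eq}
|x|\asymp\varepsilon^{-1},\qquad |y|\asymp\varepsilon^{-d},\qquad y'\sim(1-d^{-2})x .
\end{equation}

Put $B=\{|x|\le C_2\varepsilon^{-1/d},\ |y|\le C_1\varepsilon^{-1}\}$, where $C_1$ and then $C_2$ are large. On $B$ we have $\delta y^d=o(1)$. By~\eqref{bounded_eq} and~\eqref{critical_eq}, a point with bounded orbit that is critical or lies in $B$ is mapped into the interior of $B$.

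If two points of $B$ have the same image, then their coordinate differences satisfy
$$
|\Delta y|\lesssim\varepsilon^{-(d-1)/d}|\Delta x|,\qquad |\Delta x|\lesssim|\delta|\,\varepsilon^{-(d-1)}|\Delta y| .
$$
The product of the two factors is $\varepsilon^{(d^2-1)(1-1/d)}$, which tends to zero. So $f$ is injective on $B$, and the same estimate shows that it is an immersion there.

The line at infinity has a trapping neighborhood. The compact set of points that never enter it depends upper semicontinuously on $f\in\cF$. Hence the properties just proved persist under small perturbations, which gives~\ref{Henon_1}.

For~\ref{Henon_2}, take $R=(4|a|)^{1/d}$. If a point with bounded orbit has $|y|\le2R$, then $|x|\le R$, $|y'|\le R+1$ and $|x'|\le R$. Therefore $|x|^d\ge|a|-3R$, and $|x|\ge3$. Every bounded orbit in $B$ enters the region $|y|\le R+1$ within a number of steps that depends only on $a$ and $\delta$. In particular, the cycle and its homoclinic orbits lie in this region.

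We choose $\delta$ so that $|x|\ge3$ also holds along every bounded critical orbit $(x_j,y_j)_{j\ge0}$. Suppose that $|x_i|<3$; by~\eqref{critical_eq}, $i\ge1$. Then $|y_{i+1}|\le4$ and $|x_{i+1}|\le R$, so $\frac12\le|y_i/a|\le2$. Backward induction, using $y_{j+1}=x_j+o(1)$ and $by_j=x_j^d+a-x_{j+1}$, gives
$$
\tfrac12\le|y_j|/|y_{j+1}|^d\le2\qquad\text{for }1\le j<i .
$$
Hence, for large $|a|$,
$$
0.9\le\frac{\log|y_1|}{d^{\,i-1}\log|a|}\le1.1 .
$$
On the other hand, $\log|y_1|=\log(1/\varepsilon)+O(1)$ by~\eqref{critical_eq}. These statements are incompatible if $\log(1/\varepsilon)=\frac32d^{\,l}\log|a|$ with $l$ a large integer. We take such values of $\delta$.

Along all the orbits under consideration we now have $|x|\ge3$ and $d|\delta||y|^{d-1}\le1$. So $Df$ maps the cone $\{|v_2|\le|v_1|\}$ strictly into itself and multiplies $|v_1|$ by at least $5$. By upper semicontinuity, the same holds for nearby maps, with the factor $2$. Vectors of this cone are therefore never mapped to vectors tangent to the local stable manifold, or to zero. The tangent vectors of the unstable curve lie in the cone, and so does $(1,0)$. This proves~\ref{Henon_2}.
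\end{proof}

The next proposition is a version of the persistence argument of~\cite{BHI}.

\begin{proposition}\label{persistence_prop}
In the homoclinic or critical case, let $O\subset\Omega$ be a coordinate ball on which Proposition~\ref{Henon_prop}\ref{Henon_1} holds with the same $B$. If $O$ is not free, then the projection of $\bigcup_j\cP_j$ is dense in $O$.
\end{proposition}
\begin{proof}
Let $\Delta\Subset O$ be either a point or a round disc in a complex line, and let $Q=\Delta\times\bbC$. Suppose that $\dim Q_j\le1$ for all $j$, and let $X$ be a tangency curve over $Q$. We claim that $X$ is hyperbolic and that $\lambda$ has a limit in $\Delta$ only on a set of measure zero.

If $|s|$ is small, the forward orbit of $\psi_\lambda(s)$ lies in $B$. In the critical case, injectivity on $B$ and~\eqref{connection_eq} then give $f(\Phi_\lambda(t))=f(\psi_\lambda(s))$. The cycle contains no critical value, so $1/s$ is bounded on $X$. One of the bounded functions $\lambda$ and $1/s$ is nonconstant, so $X$ is hyperbolic. The function $s$ has finite limits almost everywhere, and the claim follows from Proposition~\ref{tame_prop}\ref{tame_2}.

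In the homoclinic case, the map $(\lambda,\Phi_\lambda(t))\colon X\to\Delta\times B$ is bounded and nonconstant. So $X$ is hyperbolic, and this map has limits almost everywhere. Consider a point at which these limits exist and $\lambda\to\lambda_*\in\Delta$. The cluster set of $t$ is not the whole sphere, since $\Phi_{\lambda_*}$ is nonconstant. So at almost every such point, $t$ has a limit $t_*\in\bbC^*$.

For small $|s|$, injectivity gives $\Phi_\lambda(t)=\psi_\lambda(s)$. If $0$ were a cluster value of $s$, we would get $\Phi_{\lambda_*}(t_*)=q$. The backward orbit of this point along the unstable curve lies in $B$. By injectivity, $\Phi_{\lambda_*}(u^{-i}t_*)=q$ for all $i\ge0$, which is impossible. By Plessner's theorem, $s$ has a finite limit at almost every point under consideration. The claim again follows from Proposition~\ref{tame_prop}\ref{tame_2}.

If $\Delta$ is a point, then $\dim Q_j\le1$ automatically, and the claim says that there are no tangency curves. So the fibers of $\cP_j$ over $O$ are discrete. Hence $\dim Q_j\le1$ also when $\Delta$ is a disc. In that case the claim says that $\lambda\colon\bbD\to\Delta$ is a nonconstant inner function, and so has dense image. It remains to apply this to all discs through a point near which some $\cP_j$ has a local section.
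\end{proof}

\begin{proof}[Proof of Lemma~\ref{free_lemma}]
In the heteroclinic case, take $\Gamma$ and $G$ from Proposition~\ref{trapping_prop}. The line through $\chi(\lambda_0)$ in the direction of $\sigma$ meets $\Sigma$ in a finite set. Choose a path in this line that avoids $\Sigma$ and goes to $\cK$ through the region $0<|\sigma|<1$. By Proposition~\ref{fibers_prop}, it has a lift to $\Gamma$ that starts in the required component of the fiber. Let $T$ be the component containing this lift of the part of $\Gamma$ lying over the line with $\Sigma$ removed.

In the other two cases, let $\Gamma\subset\cM_m$ be an irreducible component of the family of marked H\'enon maps $f_{a,b,0}$. On it, $\sigma\nu=b^m$. For fixed $b$ and $a\to\infty$ the map is a horseshoe, and one eigenvalue tends to infinity. So $\chi$ is dominant on $\Gamma$.

Choose a path from $\chi(\lambda_0)$ to $\cK$ as before. Choose a second path in $\{0<|\sigma|<1<|\nu|\}\setminus\Sigma$ from $\chi(\lambda_0)$ to a point where $|\sigma\nu|=1$ and $|\nu|$ is very large. Lift both paths to $\Gamma$, starting at the same point of the required component. At the end of the second lift, $|b|=1$. Also $|a|\ge a_0(d)$ there, since the eigenvalues are bounded when $a$ is bounded.

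The map $\chi$ is a local biholomorphism on $\Gamma$ along the lifts. So for small $\delta$, the lifts can be deformed into the family $f_{a,b,\delta}$ without changing their images under $\chi$. The starting point stays in the same component of the fiber. We take a small $\delta$ from the sequence in Proposition~\ref{Henon_prop}\ref{Henon_2}. The choice of $\delta$ made there is unaffected by the change of $(a,b)$ at the endpoint, which is $O(\delta)$.

Let $G$ be a thin neighborhood of the union of the two deformed paths, such that $G\cap\{|\sigma|<1\}$ is connected. Removing a proper algebraic subset does not disconnect it, so $G\cap\Omega$ is connected. By Proposition~\ref{persistence_prop}, the closure of the projection of $\bigcup_j\cP_j$ is open and closed in $G\cap\Omega$. By Proposition~\ref{Henon_prop}\ref{Henon_2}, it misses a neighborhood of the end of the second path. Hence $G$ is free.

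Finally, consider the curve $\{\nu=\nu(\lambda_0)\}$ in the marked family with this $\delta$. Let $T$ be the component containing the first path of the part of this curve where $\sigma$ is a local coordinate.
\end{proof}

\section{Proofs of Theorem~\ref{main_theorem_1} and Theorem~\ref{main_theorem_2}}\label{proof_section}

\subsection{There are no permanent tangencies}

\begin{proof}[Proof of Lemma~\ref{main_lemma}]
Suppose that some $\cP_{j_0}$ is nonempty. It has a holomorphic section $(t^0(\lambda),s^0(\lambda))$ over a ball $O\subset\Omega$. We increase $j_0$ so that the corresponding points~\eqref{connection_eq} lie in a small neighborhood of $q$, in which $f^m$ is invertible and the local stable manifold is the graph of $w_\lambda$. Wherever it makes sense, put
$$
H_j(\lambda,t):=y-w_\lambda(x),\qquad\text{where }(x,y)=f^{jm}(\Phi_\lambda(t)).
$$
If $H_{j_0}$ vanishes identically near the section, then $t$ can be varied freely, and we can choose a section with constant $s^0$. So, after shrinking $O$, we may assume one of the following:
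\begin{enumerate}[(a)]
\item\label{alt_a} $s^0$ is constant;
\item\label{alt_b} for every $\lambda\in O$, the germ of $H_{j_0}(\lambda,\cdot)$ at $t^0(\lambda)$ is nonzero.
\end{enumerate}
In case~\ref{alt_b}, the same is true for $H_j$ with any $j\ge j_0$.

\textit{Step 1: an auxiliary surface.} Take $\lambda_0\in O$. Let $G$ and $T$ be given by Lemma~\ref{free_lemma}, and let $\tau_0\in T$ be the start of the path. Consider the variety
$$
\{(\tau,\lambda)\in T\times\cM\mid\chi(\tau)=\chi(\lambda)\}.
$$
It is smooth along the fiber over $\tau_0$, and a connected component of this fiber contains both $(\tau_0,\tau_0)$ and $(\tau_0,\lambda_0)$. So one irreducible component of the variety contains the diagonal $\{(\tau,\tau)\}$ and the point $(\tau_0,\lambda_0)$. Cut it by general hypersurfaces of large degree through the diagonal and this point. By Bertini's theorem, we obtain an irreducible surface containing both.

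Let $S$ be a smooth projective model of this surface on which the projections extend to morphisms $\pi\colon S\to\overline T$ and $\lambda\colon S\to\overline\cM$ to projective completions. Let $\Delta\subset S$ be an irreducible curve that dominates the diagonal. It is ample on the generic fiber of $\pi$. Hence there is a nonempty Zariski open set $T^\circ\subset T$ such that
$$
S^\circ:=\pi^{-1}(T^\circ)\setminus\Delta
$$
is affine. In particular, every irreducible component of a fiber over $T^\circ$ meets $\Delta$.

Choose a domain $W\Subset T^\circ\cap G$ as follows. Modify the path of Lemma~\ref{free_lemma} slightly, including its endpoints, to avoid the finite set $T\setminus T^\circ$. Let $W$ be the union of a small piece of $\cS^-$ at the end of the path and a thin tube that follows the path up to this piece. We can arrange that:
\begin{itemize}
\item $W$ is regular for the Dirichlet problem, $|\sigma|<1$ on $W$, and $\sigma\ne0$ on $\overline W$;
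\item $\pi^{-1}(W)\cap\lambda^{-1}(O)$ is nonempty;
\item $\sigma\in\cS^-$ at all points of $W$ with $|\sigma|$ close to $1$;
\item the set $E:=\partial W\cap\{|\sigma|=1\}$, on which $\sigma\in\cK$, has positive harmonic measure in $W$.
\end{itemize}
The last property follows from the theorem of F.~and M.~Riesz, since the piece of $\cS^-$ has rectifiable boundary.

On $\Delta\cap\pi^{-1}(\overline W)$ we have $\lambda=\pi\in G$. Therefore
$$
K:=\pi^{-1}(\overline W)\setminus\lambda^{-1}(G)
$$
is a compact subset of the affine surface $S^\circ$.

For $c\in\bbC$ and an integer $l\ge0$, consider
$$
Q=\pi^{-1}(W)\cap\lambda^{-1}(\Omega),\qquad s=c\,\sigma^{-l}.
$$
Corollary~\ref{vertical_cor} applies to the normalization of every component of every fiber of $\pi$ over $W$. So the maps $Q_j\to W$ have discrete fibers, and $\dim Q_j\le1$ for all $j$. Taking $l=0$, we see that $s^0\circ\lambda$ is not constant on any open subset of $Q\cap\lambda^{-1}(O)$. This rules out~\ref{alt_a}. It also allows us to fix a point $z_0\in Q\cap\lambda^{-1}(O)$ with $s^0(\lambda(z_0))\ne0$.

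\textit{Step 2: the tangency reaches the unit circle.} Let $c_l$ be the value of $\sigma^ls^0$ at $\lambda(z_0)$. Then $c_l\ne0$, and $c_l\to0$ as $l\to\infty$. We take $s=c_l\sigma^{-l}$ on $Q$. The equation $\sigma^ls^0=c_l$ defines a curve through $z_0$. So there is a tangency curve $X$ through the point of the section over $z_0$.

The map $z$ sends $X$ into $K$. Hence $X$ is hyperbolic, and $z$ has a limit $z_*\in K$ almost everywhere on $\partial\bbD$. We normalize the universal covering so that $z(0)=z_0$. The set $(S^\circ\cap\pi^{-1}(W))\setminus Q$ lies in a countable union of algebraic subsets of $S^\circ$ that do not contain $z_0$. By the Luzin--Privalov theorem and Proposition~\ref{tame_prop}\ref{tame_2}, we have $\pi(z_*)\in\partial W$ almost everywhere.

Let $\omega>0$ be the harmonic measure of $E$ in $W$, as seen from $\pi(z_0)$. Composing the harmonic measure function with $\pi\circ z$, we see that $\pi(z_*)\in E$ on a set of normalized length at least $\omega$.

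Choose a regular function $h$ on $S^\circ$ that vanishes outside $\lambda^{-1}(\Lambda)$, with $h(z_0)\ne0$ and $|h|\le1$ on $K$. By Jensen's inequality, there is $\varepsilon>0$, independent of $l$, such that $|h(z_*)|<\varepsilon$ only on a set of normalized length at most $\omega/2$. The set
$$
K_0:=\lambda\big(K\cap\{|h|\ge\varepsilon\}\big)
$$
is a compact subset of $\Lambda$ that does not depend on $l$. For every $l$, there is a set $\Xi\subset\partial\bbD$ of positive measure on which
$$
\lambda_*:=\lambda(z_*)\in K_0\cap\Lambda^+\qquad\text{and}\qquad\sigma_*\in\cK .
$$
Here we have used the Luzin--Privalov theorem again to discard the relations $u^k=u'$.

The eigenvalue $\nu$ is constant on $K_0$. Choose $M$ so that $f^m$ is $M$-bounded at $q$ for all $\lambda$ in a neighborhood of $K_0$. Let $\varrho_0$ be given by the Crossing Lemma, and now fix $l$ so that $|c_l|<\varrho_0/2$. By part~\ref{cross_1} of that lemma, all points of $\Xi$ are tame. By Proposition~\ref{tame_prop}\ref{tame_1}, for almost every $\xi\in\Xi$ there is $j$ such that $\kappa(\St(\xi))\subset X_j$, and $t$ has a limit $t_*$. In the limit,
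$$
f_*^{jm}(\Phi_{\lambda_*}(t_*))=\psi_{\lambda_*}(\sigma_*^{\,j-l}c_l).
$$
The modulus $\varrho$ of the $x$-coordinate of this point satisfies $0<\varrho<\varrho_0$.

We claim that for almost every $\xi\in\Xi$, the germ of $H_j(\lambda_*,\cdot)$ at $t_*$ is nonzero. There are countably many choices of $j$ and of a chart on $\cC$. If the claim fails, then for one such choice all the derivatives $\partial_t^iH_j$ tend to zero on a set of positive measure. By the Luzin--Privalov theorem, they all vanish on an open subset of $X$. Join this subset to the base point by a path in $X$. Increase $j$ so that $H_j$ is defined along the whole path. By analytic continuation, the germ of $H_j(\lambda(z_0),\cdot)$ vanishes, which contradicts~\ref{alt_b}. We fix $\xi$ for which the claim holds.

\textit{Step 3: the contradiction.} Choose a small closed disc about $t_*$ such that $H_j(\lambda_*,\cdot)$ has no zeros on its boundary and $\frac34\varrho<|x|<\frac54\varrho$ on it. Complete $(\sigma,\nu)$ to local coordinates $(\sigma,\nu,v)$ on $\Lambda$ near $\lambda_*$. In a suitable small product neighborhood of $\lambda_*$, the set $\{\sigma\in\cS^-\}$ is connected. On this set, $H_j(\lambda,\cdot)$ is uniformly close to $H_j(\lambda_*,\cdot)$ on the disc, by part~\ref{cross_1} of the Crossing Lemma and the continuity of the coefficients of $w_\lambda$. So the discriminant~\eqref{discriminant_eq} of $H_j(\lambda,\cdot)$ is a holomorphic function of $\lambda$ there.

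The points of $\St(\xi)$ close to $\xi$ give points of $\cP_j$ over this set, with $t$ in the chosen disc. Every neighborhood in $\cP_j$ of such a point projects to a set with nonempty interior. Hence the discriminant vanishes on an open set, and so vanishes identically.

By Proposition~\ref{obstruction_prop}, the unobstructed resonances near $\lambda_*$ lie in a countable union of analytic sets of codimension at least two. So we can fix $(\nu,v)$, arbitrarily close to its value at $\lambda_*$, in such a way that the resulting family parametrized by $\sigma$ has only obstructed resonances. This family satisfies all the hypotheses of part~\ref{cross_2} of the Crossing Lemma, which is a contradiction.
\end{proof}

\subsection{Completion of the proofs}

\begin{proof}[Proof of Theorem~\ref{main_theorem_2}]
There are countably many choices of periods and cases. The image of each $\cM\setminus\Lambda$ in $\overline\cF$ is thin. So we may assume that all marked cycles under consideration belong to the corresponding sets $\Lambda$. We will use that the image of an analytic set under a holomorphic map is thin if the image of each irreducible component has empty interior.

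A cycle, viewed as a connection, is transverse. There are no other connections that start at an attracting cycle, and every connection that ends at an attracting cycle is transverse. Four possibilities remain.

\textit{From a saddle to a saddle.} For a suitable marking, a non-transverse connection gives a point of some $\cZ_j$ in the homoclinic or heteroclinic case. By Lemma~\ref{main_lemma}, the projection of $\cZ_j$ is thin.

\textit{From a repelling cycle to a saddle.} If the connection is not transverse, then the image of $Df^{j-i}(z_i)$ is tangent to $W^s_{\rm loc}$ at $z_j$ for some $i<j$. For the largest such $i$, the point $z_i$ is critical. It gives a point of one of the sets $\cZ_{j'}$ in the critical case, and Lemma~\ref{main_lemma} applies again.

\textit{From a saddle to a repelling cycle.} Such an orbit lands on the repelling cycle. So it suffices to show that each component of the analytic set
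$$
\{(\lambda,t)\in\Lambda^+\times\bbC\mid\Phi_\lambda(t)=q\},\qquad\Lambda^+\subset\cM_{m,n},
$$
has a projection with empty interior. Otherwise this set has a local section near some $\lambda_0$. By Proposition~\ref{fibers_prop}, the level set of $\chi$ through $\lambda_0$ contains an irreducible algebraic curve joining $\lambda_0$ to the family $\Gamma$ of Proposition~\ref{trapping_prop}. Restrict the analytic set to this curve, and let $X$ be the normalization of a one-dimensional component.

The map $\lambda$ on $X$ omits the neighborhood $G$ of $\Gamma$. As in Corollary~\ref{vertical_cor}, $X$ is hyperbolic, and on its universal covering $\lambda$ has limits in $\Lambda^+$ almost everywhere. At such points, $0$ is not a cluster value of $t$, because $p\ne q$. By Plessner's theorem, $t$ has finite limits almost everywhere. Then the covering map converges in $X$ along a radius, which is impossible.

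\textit{From a repelling cycle to a repelling cycle.} A non-transverse connection passes through a critical point and then lands on a periodic point $q$. For each $j$, the condition that $q$ is a critical value of $f^j$ is algebraic on the part of $\cM_m$ over $\cF$. It fails near $(x^d,y^d)$ for cycles in $(\bbC^*)^2$. By irreducibility, it defines a proper subvariety.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{main_theorem_1}]
The function $\sigma$ is nonconstant on the irreducible variety $\cM_m$. So $\{|\sigma|=1\}$ is a nowhere dense real analytic subset of $\cM_m$. Together with the discussion after Theorem~\ref{GT_theorem}, this shows that the maps with a non-hyperbolic cycle form a meagre set of measure zero. By Theorem~\ref{main_theorem_2}, so do the maps with a non-transverse connection.
\end{proof}

\begin{thebibliography}{BHI05}

\bibitem[Buz97]{Buzzard_Newhouse}
G.~T. Buzzard, \emph{Infinitely many periodic attractors for holomorphic maps of 2 variables}, Ann. of Math. (2) \textbf{145} (1997), 389--417.

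\bibitem[Buz98]{Buzzard_KS}
G.~T. Buzzard, \emph{Kupka--Smale theorem for automorphisms of $\bbC^n$}, Duke Math. J. \textbf{93} (1998), 487--503.

\bibitem[BHI05]{BHI}
G.~T. Buzzard, S.~L. Hruska and Yu.~Ilyashenko, \emph{Kupka--Smale theorem for polynomial automorphisms of $\bbC^2$ and persistence of heteroclinic intersections}, Invent. Math. \textbf{161} (2005), 45--89.

\bibitem[GM05]{GM}
J.~B. Garnett and D.~E. Marshall, \emph{Harmonic measure}, Cambridge University Press, 2005.

\bibitem[GT24]{GT}
I.~Gorbovickis and J.~Taflin, \emph{Independence of multipliers in several variables complex dynamics}, arXiv:2411.12856.

\bibitem[Kal99]{Kaloshin}
V.~Yu. Kaloshin, \emph{An extension of the Artin--Mazur theorem}, Ann. of Math. (2) \textbf{150} (1999), 729--741.

\bibitem[MS11]{Marmi_Sauzin}
S.~Marmi and D.~Sauzin, \emph{A quasianalyticity property for monogenic solutions of small divisor problems}, Bull. Braz. Math. Soc. \textbf{42} (2011), 45--74.

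\bibitem[P\"os86]{Poschel}
J.~P\"oschel, \emph{On invariant manifolds of complex analytic mappings near fixed points}, Exposition. Math. \textbf{4} (1986), 97--109.

\bibitem[Shu69]{Shub}
M.~Shub, \emph{Endomorphisms of compact differentiable manifolds}, Amer. J. Math. \textbf{91} (1969), 175--199.

\bibitem[Ver76]{Verdier}
J.-L. Verdier, \emph{Stratifications de Whitney et th\'eor\`eme de Bertini--Sard}, Invent. Math. \textbf{36} (1976), 295--312.

\end{thebibliography}

\end{document}
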